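\documentclass[a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\OT}{\widetilde{\mathcal{O}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\TA}{T_{\mathcal A}}

\title{Fractional Packing over Cones with Linear Dependence on $1/\eps$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study packing problems $\max\{c^\top x : Ax\le b,\ x\in C\}$ with $m$ packing constraints and a cone $C$ that is accessible only through a separation oracle. Holzhauser and Krumke compute a $(1-\eps)$-approximate solution with $\OO(\eps^{-2}m\log m)$ oracle calls and linear work per call, and they ask whether the dependence on $1/\eps$ can be made subquadratic. We give a Las Vegas algorithm that needs $\OO(\eps^{-1}m\log^2(m/\eps))$ calls in expectation, with the same oracle, the same work per call and the same initialization cost. It also yields a method for Lipschitz convex minimization that uses the memory of gradient descent and, at inverse polynomial accuracy, polynomially fewer queries. Finally, we show that no algorithm with nearly linear memory that outputs a dual solution can reduce the number of calls to $m\cdot\mathrm{polylog}(m/\eps)$.
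\end{abstract}

\section{Introduction}

A packing problem over a cone has the form
\begin{equation}\label{eq:P}
 \OPT=\max\{c^\top x : Ax\le b,\ x\in C\},
\end{equation}
where $A\in\R_{\ge0}^{m\times n}$ has $N$ non-zero entries, $b>0$, the signs of $c$ are arbitrary, and $C$ is generated by a finite set $S$ of non-zero, non-negative vectors. Typically, $S$ consists of the exponentially many paths, cycles or trees of a network. It is given by a separation oracle $\mathcal A$ that finds, in time $\TA$, a generator of negative cost if there is one.

Multiplicative weight methods for such problems were developed by Plotkin, Shmoys and Tardos~\cite{PST}, Grigoriadis and Khachiyan~\cite{GrK}, Garg and K\"onemann~\cite{GK}, and Fleischer~\cite{Fl}. Building on the last two, Holzhauser and Krumke~\cite[Lemma~13, Theorem~14]{HK} approximate \eqref{eq:P} within a factor $1-\eps$ in time
\begin{equation}\label{eq:old}
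 \OO\bigl(\eps^{-2}\,m\log m\cdot(N+\TA)+\TA^2\bigr)
\end{equation}
if the oracle is strongly combinatorial. They raise the question of a subquadratic dependence on $1/\eps$ and expect it to come at a price elsewhere.

The methods with a better dependence on $\eps$ that we know of do pay such a price. Bienstock and Iyengar~\cite{BI} solve quadratic instead of linear subproblems. The $1/\eps$ bounds of Allen-Zhu and Orecchia~\cite{AO} and of Diakonikolas and Kornowski~\cite{DK} concern explicit programs, so their running time would grow with the size of $S$. Cutting plane methods~\cite{LSW,JLSW} need only $\OO(m\log(m/\eps))$ calls, but spend about $m^2$ operations on each. Writing $\OT$ to suppress powers of $\log(m/\eps)$, the best previous bound for \eqref{eq:P} is thus, to our knowledge and apart from initialization,
\[
 \OT\bigl(\min\{\eps^{-2}m(N+\TA),\ m(N+\TA)+m^3\}\bigr).
\]

In this paper, we replace \eqref{eq:old} by the expected running time
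\begin{equation}\label{eq:new}
 \OO\bigl(\eps^{-1}\,m\log^2(m/\eps)\cdot(N+\TA)+\TA^2\bigr).
\end{equation}
Up to logarithmic factors, this beats both previous bounds whenever $1\ll1/\eps\ll m^2/(N+\TA)$. For example, if $N+\TA=\OT(m)$ and $\eps=m^{-1/2}$, both of them are $\OT(m^3)$, whereas \eqref{eq:new} is $\OT(m^{5/2})$. There is no conflict with the $\eps^{-2}$ lower bound of Klein and Young~\cite{KY}, which applies only as long as it stays below $\sqrt m$. The algorithm has the following further properties:
\begin{itemize}
\item It is randomized, but its output is always correct and is certified by a dual solution.
\item It stores $\OO(m+n)$ numbers besides the input and the workspace of the oracle.
\item As in~\cite{HK}, only the initialization looks inside the oracle. For a black-box oracle, a doubly logarithmic number of calls replaces the term $\TA^2$.
\end{itemize}

Section~\ref{sec:pre} fixes the model and recalls the ideas we build on. Section~\ref{sec:cones} expresses the oracle in terms of a violation function. Section~\ref{sec:alg} presents the algorithm for a given upper bound on $\OPT$, and Section~\ref{sec:bound} supplies this bound and proves the main result, Theorem~\ref{thm:main}. Section~\ref{sec:app} derives the running times in Table~\ref{tab} and the two results on bounded memory.

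\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|}\hline
\textbf{Problem} & \textbf{Framework of \cite{HK}} & \textbf{This paper}\\\hline
Budget-constrained maximum flow & $\OT(m^2/\eps^2)$ & $\OT(m^2/\eps)$\\
Budget-constrained minimum cost flow & $\OT(nm^2/\eps^2)$ & $\OT(nm^2/\eps)$\\
The same for generalized flows & $\OT(n^2m^2/\eps^2)$ & $\OT(n^2m^2/\eps)$\\
Flows in acyclic processing networks & $\OT(m^2/\eps^2)$ & $\OT(m^2/\eps)$\\
Weighted spanning tree packing & $\OT(m^2/\eps^2)$ & $\OT(m^2/\eps)$\\
Matroid base packing & $\OT(m^2F(m)/\eps^2)$ & $\OT(m^2F(m)/\eps)$\\\hline
\end{tabular}
\caption{The two frameworks compared. In this table, $m$ counts edges or elements, $n$ counts nodes, and $F(m)$ is the time of an independence test.}\label{tab}
\end{table}

\section{Preliminaries}\label{sec:pre}

\subsection{Model and Notation}

Throughout, $0<\eps\le\frac12$. Arithmetic operations, comparisons, $\exp$, $\ln$, rounding down, and drawing a uniform number from $[0,1)$ take unit time. We write $|u|$ for the $\ell_1$-norm of a vector, $\one$ for the all-one vector, and $r_\pm=\max\{\pm r,0\}$ for $r\in\R$. Vectors are compared and rounded componentwise. Following~\cite{HK}, an oracle is \emph{strongly combinatorial} if it handles its input only by additions, subtractions, multiplications with constants, and comparisons.

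\subsection{Multiplicative Weights}

The method of Garg and K\"onemann~\cite{GK} gives each constraint a price that is exponential in its load, and it repeatedly adds the generator with the best ratio of profit to price. If loads are measured in units of the exponent, they must grow to about $\eps^{-1}\log m$, while each step raises them by at most $\eps$. We keep the first of these two factors $1/\eps$ and remove the second.

\subsection{The Bouncy Particle Sampler}

The sampler of Peters and de With~\cite{PdW} and of Bouchard-C\^ot\'e, Vollmer and Doucet~\cite{BVD} reflects the velocity of a particle at a rate equal to the rate of increase of a potential $U$. This leaves the density $e^{-U}$ invariant. We borrow this rule, with the prices as the velocity and their integral as the position. Our reflection is the over-relaxation step known from slice sampling~\cite{Ne}. Updating multiplicative weights according to their time average is familiar from accelerated mirror descent~\cite{KBB}, and bounding the number of bounces through the squared rate also appears in the work of Lu and Luo~\cite{LL}. We use no theorem from this literature. In particular, our process need not mix.

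\section{Packing over Cones}\label{sec:cones}

After scaling the rows, we have $b=\one$. As in~\cite{HK}, we assume that $A$ has no zero row or column and that $\TA=\Omega(n)$. A vector $y\ge0$ is \emph{dual feasible} if $y^\top Ax\ge c^\top x$ for all $x\in S$. In this case $\OPT\le|y|$.

\begin{definition}[Separation Oracle]
On input $d\in\R^n$, a \emph{separation oracle} returns some $x\in S$ with $d^\top x<0$ or reports that none exists. It is a deterministic procedure, so equal inputs produce equal answers.
\end{definition}

\begin{definition}[Columns and Violation]
Each $x\in S$ with $c^\top x>0$ has a \emph{normalized generator} $\bar x=x/|Ax|$ and a \emph{column} $(a,\gamma)=(A\bar x,c^\top\bar x)$. We also count $(0,0)$ as a column. For $t\ge0$ and $Y\in\R^m_{\ge0}$, the \emph{violation} is
\[
 V(t,Y)=\max\{t\gamma-a^\top Y : (a,\gamma)\text{ is a column}\}.
\]
\end{definition}

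A non-zero column satisfies $a\ge0$ and $|a|=1$. Since $\bar x$ is feasible, it also satisfies $0<\gamma\le\OPT$. This section and the next remain valid for infinite $S$ if maxima over $S$ or $C$ are read as suprema.

\begin{lemma}\label{lem:oracle}
For $t,v\ge0$ and $Y\ge0$, one oracle call and $\OO(N)$ operations either produce a column with $t\gamma-a^\top Y>v$ or establish that $V(t,Y)\le v$. In the second case, $(Y+v\one)/t$ is dual feasible if $t>0$.
\end{lemma}

\begin{proof}
Call the oracle with $d=A^\top(Y+v\one)-tc$. If $x\in S$ has $c^\top x\le0$, then $d^\top x\ge0$. Otherwise, $d^\top\bar x=a^\top Y+v-t\gamma$. Both claims follow.
\end{proof}

\section{General Algorithm}\label{sec:alg}

In this section, we assume that $\OPT\le1$ and aim at an additive error of $\eps/4$. Let $T$ be the least positive integer with $T\ge128\,\eps^{-1}\ln(8mT)$, and set
\[
 B=8mT,\quad \Lambda=\ln B,\quad \beta=m^2,\quad h=B^{-5},\quad \delta=h^2,\quad J=T/h.
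\]
Then $\Lambda=\OO(\log(m/\eps))$ and $T=\OO(\Lambda/\eps)$. Let $\rho\le1$ be an upper bound on the entries of $a$ over all columns. Only Section~\ref{sec:convex} uses a value other than $\rho=1$.

Since $0\le V(t,Y)\le t$, for $t\le T$ a bisection with $\OO(\Lambda)$ applications of Lemma~\ref{lem:oracle} locates $V(t,Y)$ in an interval of length at most $\delta$. Let $G(t,Y)=(a,\gamma)$ be the last column that it finds, or $(0,0)$ if it finds none. This column is a function of $(t,Y)$ alone, and
\begin{equation}\label{eq:G}
 V(t,Y)\le t\gamma-a^\top Y+\delta .
\end{equation}

We first define and analyze a random process with $J$ very short steps. Section~\ref{sec:skip} then shows how to skip all steps in which the primal solution does not change.

\subsection{Reflections}

The \emph{prices} of a load vector $q\in\R^m$ at time $t$ are $w(t,q)_i=e^{q_i-t}/m$. Fix $t$ and a column $(a,\gamma)$, and let
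\[
 s(q)=\gamma-a^\top w(t,q).
\]
This function is non-increasing in each coordinate and at most $1$. Suppose that the column is non-zero. Then $\psi(\alpha)=|w(t,q+\alpha a)|-\alpha\gamma$ is strictly convex, tends to $+\infty$ as $\alpha\to\pm\infty$, and has derivative $-s(q+\alpha a)$. So if $s(q)>0$, there is exactly one $\alpha=\alpha(q)>0$ with
\begin{equation}\label{eq:refl}
 |w(t,q+\alpha a)|=|w(t,q)|+\alpha\gamma .
\end{equation}
We call $R(q)=q+\alpha(q)a$ the \emph{reflection} of $q$.

\begin{lemma}\label{lem:refl}
If $s(q)>0$, then $\alpha(q)\gamma\ge2s(q)/\rho$. Moreover, each measurable $f\ge0$ satisfies
\[
 \int_{s>0}s(q)f(R(q))\,dq=\int_{\R^m}s(q)_-\,f(q)\,dq .
\]
\end{lemma}

\begin{proof}
By convexity, $e^{\alpha a_i}-1\le a_i(e^{\alpha\rho}-1)/\rho$. Hence \eqref{eq:refl} gives $\alpha\gamma\le(\gamma-s(q))(e^{\alpha\rho}-1)/\rho$, that is,
\[
 1-\frac{s(q)}{\gamma}\ge\frac{\alpha\rho}{e^{\alpha\rho}-1}\ge1-\frac{\alpha\rho}2 .
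\]
This is the first claim. By Fubini's theorem, it suffices to prove the second on each line parallel to $a$. On such a line, $R$ maps the decreasing branch of $\psi$ onto the increasing branch and preserves the value of $\psi$. Since $\psi'=-s$, taking this value as the variable of integration turns both sides into the same integral.
\end{proof}

We keep the loads on the lattice $\delta\Z^m$. For a lattice point $p$ with $s(p)>0$, draw $\xi,\xi'$ independently and uniformly from $[0,1)^m$ and let
\begin{equation}\label{eq:round}
 q=p-\delta\xi,\qquad p'=\delta\lfloor R(q)/\delta+\xi'\rfloor+2\delta\one .
\end{equation}
This is well defined because $s(q)\ge s(p)>0$, and we have
\begin{equation}\label{eq:sandwich}
 p+\alpha(q)a\ \le\ R(q)+\delta\one\ \le\ p'\ \le\ R(q)+3\delta\one .
\end{equation}
Let $Q(p,p')$ be the probability that \eqref{eq:round} leads from $p$ to $p'$.

\begin{lemma}\label{lem:flux}
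For each $p'\in\delta\Z^m$, we have $\sum_{p:\,s(p)>0}s(p)\,Q(p,p')\le s(p')_-$.
\end{lemma}

\begin{proof}
Let $f(r)$ be the probability that $\delta\lfloor r/\delta+\xi'\rfloor+2\delta\one=p'$. Then $\int f=\delta^m$. If $f(r)>0$, then $r\le p'$ and hence $s(r)_-\le s(p')_-$. The cells $p-\delta[0,1)^m$ are disjoint, and $s\ge s(p)$ on the cell of $p$. By Lemma~\ref{lem:refl}, the sum is therefore at most
\[
 \delta^{-m}\int_{s>0}s(q)f(R(q))\,dq=\delta^{-m}\int s(r)_-\,f(r)\,dr\le s(p')_- .\qedhere
\]
\end{proof}

\subsection{The Random Process}

Let $z(t,p)$ be $w(t,p)$ rounded up to $\delta\Z^m$. The \emph{state} of the process is a pair $(Y,p)$ of non-negative lattice vectors. Besides the state, we accumulate a vector $x\in C$. Initially, $Y=p=0$ and $x=0$. For $j=1,\dots,J$, step $j$ takes place at time $t=jh$ and has two parts.
\begin{description}
\item[Move.] Let $Y'=Y+z(t-h,p)-z(t,p)$ and $\Delta=V(t,Y')-V(t-h,Y)-2\delta$. Replace $Y$ by $Y'$.
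\item[Bounce.] With probability $1-e^{-\beta\Delta_+}$, apply \eqref{eq:round} for the column $G(t,Y')$, replace $p$ by $p'$, and add $\alpha(q)$ times the normalized generator of this column to $x$.
\end{description}
Within a step, $s$ and $Q$ refer to the time $t$ and the column $(a,\gamma)=G(t,Y')$. The next lemma shows that a bounce can only occur if $s(p)>0$, so the process is well defined.

\begin{lemma}\label{lem:delta}
In each step, $\Delta\le h\,s(p)$.
\end{lemma}

\begin{proof}
We have $Y'-Y\ge(e^h-1)w(t,p)-\delta\one\ge h\,w(t,p)-\delta\one$. By \eqref{eq:G} and $V(t-h,Y)\ge(t-h)\gamma-a^\top Y$, it follows that $\Delta\le h\gamma-a^\top(Y'-Y)-\delta\le h\,s(p)$.
\end{proof}

\subsection{Analysis}

By \eqref{eq:refl}, a reflection raises the total price by exactly the profit that it earns. As a consequence, long steps cause no second-order loss.

\begin{lemma}\label{lem:path}
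After each step of each run of the process,
\[
 Ax\le p\le(T+\Lambda)\one,\qquad c^\top x\le(T+\Lambda)\OPT,\qquad |w(t,p)|+|Y|\le c^\top x+8\le3T .
\]
\end{lemma}

\begin{proof}
The inequality $Ax\le p$ follows from \eqref{eq:sandwich}. It implies $c^\top x\le\|p\|_\infty\OPT$. The quantity $H=|w(t,p)|+|Y|$ starts at $1$, and a move raises it by at most $m\delta$. For a bounce, \eqref{eq:refl}, \eqref{eq:sandwich} and $q\le p$ give $|w(t,p')|\le e^{3\delta}(|w(t,p)|+\alpha\gamma)$, while $c^\top x$ grows by $\alpha\gamma$. Hence
\begin{equation}\label{eq:H}
 H\le e^{3\delta J}(1+m\delta J+c^\top x)\le(1+2/T)(2+c^\top x).
\end{equation}
For $\lambda=\|p\|_\infty-t$, we obtain $e^\lambda/m\le H\le2(2+T+\lambda)$. The ratio $e^\lambda/(2+T+\lambda)$ is increasing for $\lambda\ge0$. Thus $\lambda\ge\Lambda$ would imply $8T\le2(2+T+\Lambda)$, which is false. This proves the bounds on $p$ and $c^\top x$. In particular, $c^\top x\le2T$, and the last claim follows from \eqref{eq:H}.
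\end{proof}

A bounce is likely only if it is profitable. Since the total profit is bounded, so is the number of bounces.

\begin{lemma}\label{lem:count}
The expected number of bounces is at most $mT\sqrt{\rho\,\OPT}$.
\end{lemma}

\begin{proof}
Let $\pi_j$ be the probability of a bounce in step $j$, given the earlier steps. By Lemma~\ref{lem:delta}, $\pi_j\le\beta h\,s(p)_+$. By Lemma~\ref{lem:refl}, a bounce raises $c^\top x$ by at least $2s(q)/\rho\ge2s(p)/\rho$. The conditional expected gain of step $j$ is therefore at least $2\pi_j^2/(\rho\beta h)$. As the total gain is at most $2T\cdot\OPT$, we get $\sum_j\mathbb E\pi_j^2\le\rho\beta hT\cdot\OPT$. The Cauchy--Schwarz inequality yields
\[
 \sum_j\mathbb E\pi_j\le\sqrt{J\rho\beta hT\cdot\OPT}=mT\sqrt{\rho\,\OPT}.\qedhere
\]
\end{proof}

It remains to show that $Y/T$ is almost dual feasible at the end. The reason is that each state with a large violation is exponentially unlikely, while there are only $e^{\OO(m\Lambda)}$ states.

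\begin{lemma}\label{lem:viol}
With probability at least $7/8$, the final state satisfies $m\,V(T,Y)\le22\Lambda+5$.
\end{lemma}

\begin{proof}
Define
\[
 \mu_j(Y,p)=\Pr[\text{the state after step $j$ is }(Y,p)]\cdot e^{\beta V(jh,Y)-2\beta\delta j},
\]
and let $\mu_j^*$ be its maximum over all states. Then $\mu_0^*=1$.

Fix a state $(Y',p')$ that has positive probability after step $j$. All transitions into this state use the same column $G(t,Y')$, and hence the same $s$ and $Q$. For each $p$, there is at most one state $(Y_p,p)$ whose move leads to $Y'$. Let $\Delta_p$ be the corresponding value of $\Delta$. Summing over these states, we get
\[
 \mu_j(Y',p')=\sum_p\mu_{j-1}(Y_p,p)\Bigl(e^{-\beta(\Delta_p)_-}\,[p=p']+\bigl(e^{\beta(\Delta_p)_+}-1\bigr)Q(p,p')\Bigr),
\]
where the second term is absent unless $s(p)>0$. Let $u=\beta h\,s(p')_-$. Lemma~\ref{lem:delta} gives $e^{-\beta(\Delta_{p'})_-}\le e^{-u}$. Since $s\le1$ and $\beta h\le1$, it also gives
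\[
 e^{\beta(\Delta_p)_+}-1\le(1+\beta h)\,\beta h\,s(p)_+ .
\]
With Lemma~\ref{lem:flux}, we conclude that
\[
 \mu_j(Y',p')\le\mu^*_{j-1}\bigl(e^{-u}+(1+\beta h)u\bigr)\le\mu^*_{j-1}\bigl(1+u^2/2+\beta hu\bigr).
\]
By Lemma~\ref{lem:path}, $u\le\beta h|w(t,p')|\le3T\beta h$. Hence $\mu_j^*\le(1+18T^2\beta^2h^2)\mu_{j-1}^*$, and so $\mu_J^*\le\exp(18T^3\beta^2h)\le e$.

Since $2\beta\delta J\le1$, each final state $(Y,p)$ has probability at most $e^{2-\beta V(T,Y)}$. By Lemma~\ref{lem:path}, at most $(3T/\delta+1)^{2m}\le e^{22m\Lambda}$ final states are possible. Thus $\beta V(T,Y)>22m\Lambda+5$ has probability at most $e^{-3}<1/8$. The claim follows from $\beta=m^2$.
\end{proof}

\subsection{Skipping to the Next Bounce}\label{sec:skip}

A \emph{skip} advances the process to the end of the next step with a bounce, or to the end of step $J$ if there is no further bounce.

\begin{lemma}\label{lem:skip}
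From any reachable state, a skip can be simulated with $\OO(\Lambda)$ oracle calls and $\OO(\Lambda N)$ operations. The simulation can be coupled with the process such that, with probability at least $1-B^{-3}$, both reach the same step and state, and the simulated coefficient of the new generator lies in $[(\alpha-\delta^2)_+,\alpha]$.
\end{lemma}

\begin{proof}
Let $(Y,p)$ be the state after step $j_0<J$, and let $t_0=j_0h$. For $t\in[t_0,T]$, set
\[
 \bar Y(t)=Y+z(t_0,p)-w(t,p)\ge0,\qquad \varphi(t)=V(t,\bar Y(t)).
\]
For each column, $\chi(t)=t\gamma-a^\top\bar Y(t)$ has the non-decreasing derivative $\gamma-a^\top w(t,p)\in[-3T,1]$. So $\varphi$ is convex with slopes in $[-3T,1]$.

\emph{The time of the bounce.} Until the next bounce, the move of step $j$ ends at $Y+z(t_0,p)-z(jh,p)$, which lies between $\bar Y(jh)-\delta\one$ and $\bar Y(jh)$. Hence $\Delta$ differs from $\varphi(jh)-\varphi(jh-h)$ by at most $3\delta$. Using the latter value in all steps changes the distribution of the time of the bounce by at most $3\beta\delta J$ in total variation. After this change, by convexity, the last step before the bounce is distributed as
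\begin{equation}\label{eq:last}
 \max\{j\in\{j_0,\dots,J\} : \varphi(jh)\le\theta\},\qquad \theta=\varphi_0+X/\beta .
\end{equation}
Here $\varphi_0=\min_{j_0\le j\le J}\varphi(jh)$, the variable $X$ is exponential with mean $1$, and the value $J$ means that no bounce occurs.

\emph{Approximating $\varphi_0$.} The planar convex set
\[
 K=\{(t,v): t_0\le t\le T,\ \varphi(t)\le v\le\min\varphi+h\}
\]
lies in the box $[t_0,T]\times[0,T+1]$ and contains a rectangle with sides $h/(6T)$ and $h/2$. We apply the central-cut ellipsoid method~\cite[Section~3.2]{GLS}. In the plane, it reduces the area below $h^2/(12T)$ in $\OO(\Lambda)$ iterations, each with $\OO(1)$ operations on numbers of $\OO(\Lambda)$ bits. A center outside the box is cut off along a side of the box. At any other center $(t,v)$, we apply Lemma~\ref{lem:oracle} to $\bar Y(t)$. If it returns a column, then $\chi(t)>v$, and the slope of $\chi$ at $t$ provides a valid cut. Otherwise $\varphi(t)\le v$, so we record the center and discard all points above it. This cut is valid unless the center lies in $K$. As not all cuts can be valid, the lowest recorded point $(t^*,v^*)$ lies in $K$. For $j^*=\lceil t^*/h\rceil$, we get
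\[
 \varphi_0\le\varphi(j^*h)\le v^*+h\le\varphi_0+2h .
\]

\emph{Sampling.} In \eqref{eq:last}, we replace $\theta$ by $v^*+h+X/\beta$, rounded up to a multiple of $\delta$. The shift costs at most $2\beta h$ in total variation. The rounding matters only if it reaches one of the values $\varphi(jh)$, which has probability at most $\beta\delta(J+1)$. The indices with $\varphi(jh)\le\theta$ now form an interval that contains $j^*$, so bisection finds the largest one with $\OO(\Lambda)$ calls.

\emph{The bounce.} We update $Y$ by the formula above. If a bounce is due, we evaluate $G$ and draw $q$. By \eqref{eq:sandwich} and Lemma~\ref{lem:path}, $\alpha(q)\le2mT$. So $\OO(\Lambda)$ bisection steps for \eqref{eq:refl} approximate $\alpha(q)$ from below within $\delta^2$. Using this approximation changes $p'$ in \eqref{eq:round} with probability at most $\sum_i\delta^2a_i/\delta=\delta$.

The four errors add up to at most $5\beta hT\le B^{-3}$.
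\end{proof}

A \emph{round} simulates the process by skips. All bisections and ellipsoid runs have a prescribed length, so the cost of a skip is bounded even if the coupling has failed. The round is aborted if it meets a bounce with $s(q)\le0$ or if it has not reached time $T$ after $B$ skips. Otherwise, it computes $v\in[V(T,Y),V(T,Y)+\delta]$ by bisection and outputs
\[
 \hat x=x/\|Ax\|_\infty\quad(\hat x=0\text{ if }x=0),\qquad y=(Y+v\one)/T .
\]

\begin{theorem}\label{thm:round}
Let $\OPT\le1$. A round makes $\OO\bigl((1+mT\sqrt{\rho\,\OPT})\Lambda\bigr)$ oracle calls in expectation, with $\OO(N)$ operations per call. Any output is primal and dual feasible. With probability at least $2/3$, there is an output and it satisfies $|y|-c^\top\hat x\le\eps/4$.
\end{theorem}

\begin{proof}
The vector $\hat x$ is feasible by construction, and $y$ is feasible by Lemma~\ref{lem:oracle}. By Lemma~\ref{lem:skip}, the round follows the process except with probability $B^{-2}$. By Lemma~\ref{lem:count}, the expected number of skips is thus at most $mT\sqrt{\rho\,\OPT}+2$.

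By Markov's inequality, the process has $B=8mT$ or more bounces with probability at most $1/8$. So with probability at least $3/4-B^{-2}\ge2/3$, the round follows the process to its end and the conclusion of Lemma~\ref{lem:viol} holds. Let $P$ be the final profit of the process. The simulated profit is at least $P-1$, and the simulated loads are no larger than those of the process. By Lemma~\ref{lem:path},
\[
 c^\top\hat x\ge\frac{P-1}{T+\Lambda}\ge\frac{P-1-\Lambda}{T},\qquad |y|\le\frac{(P+8)+(22\Lambda+5)+m\delta}{T}.
\]
The gap is at most $(23\Lambda+15)/T\le32\Lambda/T\le\eps/4$.
\end{proof}

\section{Determining an Upper Bound}\label{sec:bound}

We now drop the assumption $\OPT\le1$. Let $\gamma^*=V(1,0)$ be the largest profit of a column. Since $\gamma^*\one$ is dual feasible, $\gamma^*\le\OPT\le m\gamma^*$. By Lemma~\ref{lem:oracle}, one call decides whether $\gamma^*>v$. In particular, it detects the case $\gamma^*=0$, in which $x=0$ and $y=0$ are optimal. Otherwise, let
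\[
 \Gamma=\max_j\frac{c_j}{\sum_iA_{ij}}\ge\gamma^*,\qquad \kappa=\Gamma/\gamma^* .
\]
If the unscaled data and the generators are integral with entries of absolute value at most $M$, then $\kappa\le mnM^4$. The following lemma adapts the two initializations of~\cite[Section~5]{HK}.

\begin{lemma}\label{lem:init}
A number $W$ with $\OPT\le W\le2m\cdot\OPT$ can be found in time $\OO((N+\TA)\log\log4\kappa)$. For a strongly combinatorial oracle, it can also be found in time $\OO(N+\TA^2)$.
\end{lemma}

\begin{proof}
Doubling and then bisecting on $i$ finds the least integer $i\ge1$ with $\gamma^*>2^{-i}\Gamma$ in $\OO(\log\log4\kappa)$ calls. Take $W=2^{1-i}m\Gamma$.

For the second claim, we use Megiddo's parametric search~\cite{Me}. Run the oracle on $vA^\top\one-c$ with a symbolic value $v$ from an interval $(l,r)$ such that $l<\gamma^*\le r$, starting with $(0,\Gamma)$. If a comparison has its breakpoint $v'$ in $(l,r)$, decide by an ordinary call whether $\gamma^*>v'$. Replace $l$ by $v'$ if so, and $r$ by $v'$ if not. At the end, the oracle takes the same branches for all $v\in(l,r)$. It returns a generator for $v$ close to $l$, hence for all $v\in(l,r)$, and so $\gamma^*=r$. Take $W=mr$.
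\end{proof}

Rounds with a poor upper bound are cheap and improve the bound. This gives our main result.

\begin{theorem}\label{thm:main}
Given a separation oracle for $S$ running in time $\TA$, there is a Las Vegas algorithm that computes a feasible solution $x$ of \eqref{eq:P} and a dual feasible $y$ with $c^\top x\ge(1-\eps)\,b^\top y\ge(1-\eps)\OPT$ in expected time
\[
 \OO\Bigl(\bigl(\eps^{-1}m\log^2(m/\eps)+\log\log4\kappa\bigr)(N+\TA)\Bigr).
\]
For a strongly combinatorial oracle, this can also be done in expected time
\[
 \OO\bigl(\eps^{-1}m\log^2(m/\eps)\cdot(N+\TA)+\TA^2\bigr).
\]
\end{theorem}

\begin{proof}
Start with $W$ from Lemma~\ref{lem:init} and repeat the following. Run a round for the objective $c/W$. If it has an output, multiply $y$ by $W$. Stop if $c^\top\hat x\ge(1-\eps)|y|$, and otherwise replace $W$ by $\min\{W,|y|\}$. Since $y$ is always dual feasible, $W\ge\OPT$ holds throughout and the final answer is correct.

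Call a round successful if $|y|-c^\top\hat x\le\eps W/4$. Given the past, this has probability at least $2/3$. If $W\le4\,\OPT$, a successful round stops the algorithm. If $W>4\,\OPT$, it gives $|y|\le\OPT+W/4\le W/2$. Hence the ratio $W/\OPT$ spends an expected number of at most $3/2$ rounds in $[1,4]$, and likewise in each of the $\OO(\log 2m)$ ranges $(2^i,2^{i+1}]$ with $i\ge2$. By Theorem~\ref{thm:round}, the expected number of calls in all rounds is
\[
 \OO\Bigl(mT\Lambda+\sum_i(1+2^{-i/2}mT)\Lambda\Bigr)=\OO(mT\Lambda)=\OO\bigl(\eps^{-1}m\log^2(m/\eps)\bigr).\qedhere
\]
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Network Flow and Packing Problems}

For the problems in Table~\ref{tab}, we use the cones and oracles of~\cite[Section~6]{HK}. In the order of the table, the oracles take time $\OT(m)$, $\OO(nm)$, $\OT(n^2m)$, $\OO(m)$, $\OT(m)$ and $\OT(mF(m))$. In the first and the last case, all generators have the same profit. Each of our queries, and also the computation of $\gamma^*$, then amounts to one minimization with non-negative costs. In the other cases, $\gamma^*$ is given by the initial most violated dual constraint, which is computed in~\cite{HK} in time $\OT(m\TA)$. The last column of the table thus follows from the proof of Theorem~\ref{thm:main}.

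Some of these problems have faster specialized algorithms; see~\cite{CKL} for minimum cost flows and~\cite{CQ} for tree packings. The table compares only the general frameworks.

\subsection{Convex Minimization with Linear Memory}\label{sec:convex}

Let $f$ be convex and $1$-Lipschitz on the Euclidean unit ball of $\R^k$, with minimum $f^*$. A \emph{first-order query} returns the value of $f$ and a subgradient of norm at most $1$. Woodworth and Srebro~\cite{WS} asked how the number of queries trades off against memory. An algorithm has \emph{$M$ bits of memory} if each query and the output are functions of an $M$-bit state, which is updated after each answer by an arbitrary randomized rule.

\begin{lemma}\label{lem:red}
Let $m=2k$, $D=\lceil8\sqrt k\rceil+3$, $A=(I\mid\one)\in\R^{m\times(m+1)}$, $b=\one$ and $c=2D\,e_{m+1}$. For each $f$, there is a possibly infinite set $S$ with $\OPT\le D/4$ and $\rho\le2/m$ whose separation oracle can be simulated with one first-order query per call. Each dual feasible $y$ with $|y|\le\OPT+\eta/8$ determines a point of the ball at which $f\le f^*+\eta$.
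\end{lemma}

\begin{proof}
Subtracting $\lfloor f(0)\rfloor$, we may assume that $-2\le f\le2$. (This takes one initial query, and it suffices to remember this integer modulo $4$.) For $u\in\R^k$, let $\nu(u)=\max\{1,\|u\|_2\}$, $\bar u=u/\nu(u)$ and
\[
 \Phi(u)=\nu(u)\bigl(f(\bar u)+3\bigr)-3\ \ge\ f(\bar u).
\]
Let $g$ be the subgradient returned at $\bar u$, and let $\sigma=f(\bar u)-g^\top\bar u+3\in[0,6]$. The subgradient inequality gives $\Phi(u')\ge g^\top u'+\sigma\nu(u')-3$ for all $u'$. Bound $\nu(u')$ from below by $1$ if $\|u\|_2\le1$, and by $\bar u^\top u'$ otherwise. This yields an affine function $\ell_u(u')=g_u^\top u'+r_u$ with $\ell_u\le\Phi$, $\ell_u(u)=\Phi(u)$, $\|g_u\|_2\le7$ and $-3\le r_u\le3$.

Let $a_u=(8\one-g_u,\,8\one+g_u)$ and $\tau_u=(D+r_u)/(2D)\in(0,1]$. The set $S$ consists of $e_1,\dots,e_m$ and all vectors $x_u=(a_u-\tau_u\one,\ \tau_u)\ge0$. The vector $Ax_u=a_u$ has sum $8m$ and entries at most $15$, so $\rho\le2/m$. For $y=(y',y'')\ge0$ with $y',y''\in\R^k$, let $u(y)=y'-y''$. Then
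\[
 y^\top Ax_u-c^\top x_u=8|y|-D-\ell_u(u(y)),
\]
and this is smallest for $u=u(y)$.

Each input of the oracle can be written as $d=A^\top Y-tc$. If some $Y_i$ is negative, we return $e_i$. If $Y\ge0$ and $t\le0$, no generator has negative cost. Otherwise, it suffices to test $x_{u(Y/t)}$, which takes one query.

Finally, $y\ge0$ is dual feasible if and only if $8|y|\ge D+\Phi(u(y))$. A minimizer of $f$ has $\ell_1$-norm at most $\sqrt k\le(D+f^*)/8$, so it equals $u(y)$ for some feasible $y$ with $|y|=(D+f^*)/8$. Hence $\OPT\le(D+f^*)/8\le D/4$. If $y$ is feasible and $|y|\le\OPT+\eta/8$, then $u=u(y)$ satisfies $f(\bar u)\le\Phi(u)\le f^*+\eta$.
\end{proof}

\begin{theorem}\label{thm:convex}
For $0<\eta\le\frac12$, a point with $f\le f^*+\eta$ can be found with probability at least $2/3$, using $\OO(k\log(k/\eta))$ bits of memory and $\OO(k\,\eta^{-1}\log^2(k/\eta))$ first-order queries in expectation.
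\end{theorem}

\begin{proof}
Run one round on the instance of Lemma~\ref{lem:red} with $W=D/4$ and $\eps=\eta/D$. If it is successful, then $|y|\le\OPT+\eta/16$. By Theorem~\ref{thm:round} with $\rho=2/m$, it makes $\OO(\sqrt m\,T\Lambda)$ calls in expectation, which is the stated bound.

The vector $x$ is not needed. Between calls, the round keeps the lattice vectors $Y$ and $p$ and a constant number of counters, bisection bounds, ellipsoid parameters and thresholds. Each number has $\OO(\Lambda)$ bits. The column $G(t,Y)$ is recovered by repeating the call that produced it, and the bounce is completed before the next call.
\end{proof}

Gradient descent uses $\OO(k\log(1/\eta))$ bits and $\OO(\eta^{-2})$ queries. For $\eta\le k^{-1-\Omega(1)}$, Theorem~\ref{thm:convex} has the same order of memory and polynomially fewer queries. Such an improvement was previously known only for exponentially small $\eta$ (see~\cite{YB}). For the related feasibility problem, Blanchard~\cite{Bl} showed that gradient descent is Pareto-optimal.

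\subsection{A Limit for Algorithms with Linear Memory}

One would like to combine the $m\cdot\mathrm{polylog}(m/\eps)$ calls of cutting plane methods with the light iterations of multiplicative weights. Lemma~\ref{lem:red} shows that this is impossible in nearly linear memory if a dual solution is required. We use the following result of Menart, Nikolov and Shamir~\cite{MNS}, which strengthens that of Marsden et al.~\cite{MSSV}: for some accuracy $\eta=1/\mathrm{poly}(k)$, each randomized algorithm with $M$ bits of memory for the problem of Section~\ref{sec:convex} needs $\widetilde\Omega(k^2/\sqrt M)$ queries. A success probability of $2/3$ suffices here, since it can be amplified by repetition with $\OO(k\log k)$ further bits.

\begin{theorem}\label{thm:lower}
Let $m$ be even. For some $\eps=1/\mathrm{poly}(m)$, each algorithm with $M=m\cdot\mathrm{polylog}\,m$ bits of memory that finds a dual feasible $y$ with $(1-\eps)|y|\le\OPT$ with probability at least $2/3$ needs $\widetilde\Omega(m^{3/2})$ oracle calls in the worst case. This holds even for $n=m+1$ and finite $S$.
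\end{theorem}

\begin{proof}
Let $\eps=\eta/(4D)$ and run the algorithm with the simulated oracle of Lemma~\ref{lem:red}. It has at most $2^M$ possible queries and outputs. Let $S'\subseteq S$ consist of $e_1,\dots,e_m$, the generators tested at the possible queries, and the generators $x_{u(y)}$ for the possible outputs $y$. Then $S'$ is finite, its optimal value is at most that of $S$, and each simulated answer is also correct for $S'$. So the guarantee of the algorithm applies to $S'$.

An output that is feasible for $S'$ satisfies the constraint of $x_{u(y)}$ and is therefore feasible for $S$. With probability at least $2/3$, we thus obtain a feasible $y$ with $|y|\le(1+2\eps)\OPT\le\OPT+\eta/8$. This minimizes $f$ to accuracy $\eta$ with $M+\OO(1)$ bits, and the claim follows from~\cite{MNS}.
\end{proof}

\section{Conclusion}

Replacing the small steps of multiplicative weights by random reflections reduces the dependence on $1/\eps$ for packing over cones from quadratic to nearly linear, without a stronger oracle or more work per call.

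Three questions remain open. First, our algorithm is randomized, and we do not know a deterministic counterpart of Lemma~\ref{lem:viol}. Second, Theorem~\ref{thm:lower} shows that a bound of $\OT(m/\eps^{q})$ calls in nearly linear memory requires $q$ to exceed some positive constant, but it does not show that $q=1$ is optimal. Third, it does not exclude a running time of $\OT(m(N+\TA))$ for algorithms that use more memory.

\end{document}
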